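\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tran}{{\rm T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\He}{He}

\title{Spectral Denoising and Density Estimation for an Arbitrary Prior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider samples $X=\mu+g$ in $\R^d$, where $g$ is standard Gaussian noise and
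the signal $\mu$ comes from an unknown and arbitrary prior. Call a point
\emph{$L$-heavy} if the ball of radius $\sqrt L$ around it has prior mass at least
$e^{-L}$. We give two spectral algorithms that run in time $\poly(d)\,e^{O(L)}$.
The first locates every heavy point to within $O(\sqrt L)$, whatever the rest of
the prior looks like. The second estimates the density of $X$, with squared
Hellinger error of the order of the mass that is not heavy, plus $e^{-L}$.
Consequently the law of $X$ can be learned to error $\eps$ in time
$\poly(d/\eps)\,e^{O(I/\eps)}$, where $I$ is the mutual information between $\mu$
and $X$, and this exponent is optimal. Priors supported on $k$ balls of constant
radius, for which the known algorithms are quasi-polynomial, are handled in time
$\poly(d,k,1/\eps)$. The main tool is an iterative PCA in which a screening step,
analyzed by reverse hypercontractivity, takes the place of a bound on the rank.
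\end{abstract}

\section{Introduction}

Principal Component Analysis (PCA) is the standard way to remove noise from
high-dimensional data. A standard Gaussian vector in $\R^d$ has length about
$\sqrt d$. If the clean signals lie in a $k$-dimensional subspace, then projecting
onto that subspace shortens the noise to about $\sqrt k$. Abdullah, Andoni, Kannan
and Krauthgamer \cite{AAKK} studied this situation for nearest neighbor search,
with signals placed arbitrarily in the subspace. One PCA does not suffice for them.
They run it repeatedly, each time on a sample, and keep only the directions whose
singular values exceed a threshold.

Many signal models are simple without being linear. Examples are curved manifolds,
orbits of a group, and sparse combinations of unknown atoms. A set covered by $k$
unit balls may need $k$ dimensions even to approximate, so a linear projection
leaves noise of length $\sqrt k$. Yet a noisy sample carries only $O(\log k)$ bits
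about its signal, and someone who knew the set could denoise to within
$O(\sqrt{\log k})$. The natural approach to finding the set is an exhaustive search
that takes time exponential in $k$. This raises the following question.
\begin{quote}
\emph{Can every Gaussian convolution whose prior has covering number $k$ be learned
from noisy samples in time polynomial in $k$ and $d$?}
\end{quote}
Gatmiry, Kelner and Lee \cite{GKL} obtained quasi-polynomial time using diffusion
models. Do and Dao \cite{DD} recently obtained polynomial time when the prior
consists of $k$ atoms. To our knowledge the question has remained open for
continuous priors.

We answer it positively, as a special case of a guarantee that holds for
\emph{every} prior. The algorithms learn the part of the prior that is locally
heavy. The remainder may be continuous, unbounded and chosen by an adversary, and
it may hold most of the mass. The model is described in Section~\ref{sec:model}.

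\subsection{Algorithmic Results}

Both algorithms take an integer parameter $L$ and use $\poly(d)\,e^{O(L)}$ samples
and time. Let $\eta_L$ be the prior mass of the points that are not $L$-heavy. The
precise statements are Theorems~\ref{thm:locate} and~\ref{thm:density}.

The first algorithm \emph{locates the heavy points}. It outputs $e^{O(L)}$ centers
such that every $L$-heavy point is within $O(\sqrt L)$ of one of them. Mapping a
new sample to its nearest center recovers a heavy signal to within $O(\sqrt L)$.
This error does not depend on $d$. It is optimal up to a constant, as a standard
Gaussian prior on an $L$-dimensional subspace shows.

The second algorithm \emph{estimates the density} of $X$, with squared Hellinger
error $O(\eta_L+e^{-L})$. Choosing $L$ appropriately gives the following.
\begin{itemize}
\item \emph{Covering number.} If $k$ balls of radius $O(\sqrt{\log(dk/\eps)})$
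contain all but $\eta$ of the prior, we get error $O(\eta)+\eps$ in time
$\poly(d,k,1/\eps)$. For a prior on a set of doubling dimension $m$ and diameter
$\Delta$, the time is $\poly(d/\eps)(2+\Delta)^{O(m)}$.
\item \emph{Mutual information.} Every prior with $I(\mu;X)\le I$ is handled to
error $\eps$ in time $\poly(d/\eps)\,e^{O(I/\eps)}$. Conversely,
$e^{\Omega(I/\eps)}$ samples are necessary for $I\ge2$. The time complexity of this
class is therefore polynomial in its sample complexity, $d$ and $1/\eps$.
\item \emph{List decoding.} Suppose an $\alpha\le1/2$ fraction of the prior sits at
one point $\mu^*$ and the rest is arbitrary. In time $\poly(d/\alpha)$ the first
algorithm lists $\poly(1/\alpha)$ points, one of which is within
$O(\sqrt{\log(1/\alpha)})$ of $\mu^*$.
\end{itemize}

The results have three limitations. The noise covariance must be known. The density
estimate can be evaluated and sampled, but it is not itself a Gaussian mixture. The
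constants in the exponents are large, and we make no attempt to reduce them.

\subsection{Related Work}

For mixtures of $k$ Gaussians with identity covariance, PCA reduces the dimension
to $k$ \cite{VW}. Diakonikolas and Kane \cite{DK20} gave a quasi-polynomial density
estimator. Li and Liu \cite{LL} clustered mixtures with separation
$\log^{1/2+c}k$ in polynomial time, by representing high-order moment tensors
through nested rank-$k$ projections. Diakonikolas and Kane \cite{DK25} extended
this technique and obtained polynomial-time density estimation when all means lie
in one ball of radius $O(\sqrt{\log k})$. Do and Dao \cite[Theorem~9.1]{DD} removed
the bound on the means. We use the nested projections of \cite{LL,DK25}, and we
claim nothing new about density estimation for finite mixtures.

These theorems do not transfer to general priors by discretization. A learner for
exact $k$-mixtures that draws $k^C$ samples has no guarantee unless the
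discretization error is below $k^{-C}$, and refining the discretization increases
$k$. Moreover, the part of our prior that is not heavy need not have any small
discretization.

For continuous priors, the closest work is \cite{GKL}. It treats priors on $k$
balls of constant radius, under a minimum weight assumption, in quasi-polynomial
time; see also \cite{CKMM}. The nonparametric maximum likelihood estimator applies
to arbitrary priors, but its guarantees have factors exponential in the
dimension~\cite{SG}.

Outliers that are inserted before the noise are known as mean-shift contamination.
Efficient mean estimation in this model, with a majority of inliers, appears in
\cite{DIKP}. If instead the outliers are inserted after the noise, then list
decoding with error polylogarithmic in $1/\alpha$ is possible in quasi-polynomial
time, and a statistical query lower bound rules out polynomial time for such
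algorithms \cite{DKS}. Our first algorithm shows that this barrier disappears when
the outliers also carry noise.

\subsection{Techniques and Ideas}

Suppose we have a rough center $c$ and want to understand the prior within distance
$R$ of it. The relevant objects are the moment tensors of order $t=\Theta(L)$,
which are too large to write down. Following \cite{LL}, we add one tensor factor at
a time and compress by PCA after each. For $k$ atoms, the matrix to be compressed
has rank $k$. For a general prior it has full rank, and no small subspace need
contain the tensor powers of the individual signals.

We therefore compress as in \cite{AAKK}: we keep the directions above a threshold,
compute them on fresh samples, and iterate. Individual signals are lost, but we
show that \emph{averages} over sets of nearby signals survive. The number of
directions kept is governed by a trace, and here lies the main difficulty. Distant
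signals may contribute far more to the trace than nearby ones. They may be spread
so thinly that no cluster of them can be identified and removed. Left alone, they
could multiply the dimension at each of the $t$ stages.

Our remedy is a \emph{screening} step. One noisy sample can be split into several
conditionally independent views, a device known as data fission \cite{LDWR}. Two
views give a positive semidefinite matrix, as in multi-view methods \cite{AHK}. Two
more views decide how much weight the sample gets. With $D$ features, the inner
product between two views of a nearby signal is only about $\sqrt D$, and we
penalize samples for which it tends to be larger. A distant signal might have a
large mean inner product because of a rare event, which a single test would miss.
So we apply the test to many noisy copies of the views. Reverse hypercontractivity
then shows that \emph{every} signal contributes only about $\sqrt D$ to the trace.
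As a result each PCA halves the dimension until it reaches $e^{O(L)}$.

To locate the heavy points, we contract the surviving tensors with random vectors,
in the manner of tensor decomposition algorithms \cite{BKS,MSS}. This halves the
distance to each heavy point, and $O(\log d)$ rounds suffice.

The same tensors yield a linear space of functions that nearly contains the density
of the heavy part. Orthogonal projection onto that space could amplify the mass
$\eta_L$ by a factor $e^{\Theta(L)}$. Maximum likelihood has a different problem,
since the best function in the space may be negative on the outliers. We fit the
square root of a quadratic form instead, adding one top eigenvector at a time. This
step is reminiscent of Lewis weights \cite{CP} and of spectral filtering
\cite{DKK}. Its objective need not be concave, but we show that every approximate
stationary point is a good estimate.

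\section{The Model}\label{sec:model}

Let $\nu$ be any Borel probability measure on $\R^d$, and let $\gamma$ be the
standard Gaussian density. The algorithm sees independent samples $X=\mu+g$, where
$\mu\sim\nu$ and $g\sim\gamma$ are independent. Their density is
$p(x)=\int\gamma(x-\mu)\,d\nu(\mu)$. Any known nonsingular noise covariance reduces
to this case.

Throughout, $L\ge16$ is an integer and $B(z,R)$ is a closed Euclidean ball. A point
$z$ is \emph{$L$-heavy} if $\nu(B(z,\sqrt L))\ge e^{-L}$, and $\eta_L$ is the
$\nu$-measure of the points that are not. We write
$d_H^2(p,p')=\int(\sqrt p-\sqrt{p'})^2$; the total variation distance is at most
$d_H$. The notation $\norm\cdot$ means the Euclidean norm for vectors and tensors,
and the spectral norm for matrices. Logarithms are natural unless a base is shown.
We work with real arithmetic. Elementary functions and Gaussian sampling have unit
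cost, and eigendecomposition has polynomial cost.

\subsection{Preliminary Observations}

We start by relating $\eta_L$ to more familiar quantities.

\begin{lemma}\label{lem:eta}
(a) If $k$ balls of radius $\sqrt L/2$ contain all but $\eta$ of $\nu$, then
$\eta_L\le\eta+ke^{-L}$.
(b) For every prior, $\eta_L\le16\,I(\mu;X)/L$.
\end{lemma}
\begin{proof}
For (a), a ball of mass at least $e^{-L}$ consists of heavy points, and the other
balls have total mass at most $ke^{-L}$.

For (b), let $\ell(\mu)=-\log\int e^{-\norm{\mu-\mu'}^2/8}d\nu(\mu')\ge0$. An
inequality of Haussler and Opper \cite{HO}, reproved in
Appendix~\ref{app:info}, states that $\E\,\ell(\mu)\le I(\mu;X)$. If
$\ell(\mu)\le L/16$, then
$\nu(B(\mu,\sqrt L))\ge e^{-L/16}-e^{-L/8}\ge e^{-L}$. Markov's inequality
finishes the proof.
\end{proof}

The next lemma is the standard way to split a sample.

\begin{lemma}\label{lem:split}
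Let $X\sim N(\mu,I_d)$, and let $Z_1,\dots,Z_m\sim N(0,mI_d)$ be independent of
each other and of $X$, with average $\bar Z$. Then the vectors $X_a=X+Z_a-\bar Z$
are independent, each with law $N(\mu,mI_d)$.
\end{lemma}
\begin{proof}
They are jointly Gaussian with mean $\mu$. The cross-covariance of $X_a$ and $X_b$
is $(1+m(\delta_{ab}-1/m))I_d=m\delta_{ab}I_d$.
\end{proof}

Finally, a noisy sample can select a good candidate from a list.

\begin{lemma}\label{lem:nearest}
Fix $\mu\in\R^d$, a finite set $\cL\subset\R^d$ and $a>0$. Let $\hat c$ be the
point of $\cL$ nearest to $\mu+g$. With probability at least
$1-|\cL|e^{-a^2/2}$, we have $\norm{\mu-\hat c}\le\dist(\mu,\cL)+2a$.
\end{lemma}
\begin{proof}
Let $c^*\in\cL$ be nearest to $\mu$. With the stated probability,
$\ip{g,c-c^*}\le a\norm{c-c^*}$ for all $c\in\cL$. Then
\[
\norm{\mu-\hat c}^2-\norm{\mu-c^*}^2\le2\ip{g,\hat c-c^*}
\le2a\,(\norm{\mu-\hat c}+\norm{\mu-c^*}).\qedhere
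\]
\end{proof}

\section{Warmup: Iterative PCA with Exact Moments}\label{sec:warmup}

In this section and the next two, we fix a center $c$, a radius $R$ and an order
$t$. For a signal $\mu$, put $v=(\mu-c)/R$. Call $\mu$ \emph{near} if
$\norm v\le1$. We want a short description of the tensors
\[
T_j(S)=\int_S v^{\otimes j}\,d\nu(\mu),\qquad S\subseteq B(c,R)\text{ Borel},\quad j\le t .
\]
Each of them has norm at most $1$.

The description is a \emph{nested sequence} $Q_0=1,Q_1,\dots,Q_t$, where $Q_j$ is a
matrix with orthonormal rows that acts on $(\R^d)^{\otimes j}$. Stage $j$ starts
from $U=Q_{j-1}\otimes I_d$ and makes a number of \emph{passes}. A pass replaces
$U$ by $GU$, where $G$ has orthonormal rows. The last $U$ of the stage is $Q_j$. We
store only the matrices $G$. From them, $U(y_1\otimes\dots\otimes y_j)$ can be
computed one factor at a time. We write $P_j=Q_j^\tran Q_j$ for the projector onto
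the row space of $Q_j$.

A pass in stage $j$ has \emph{loss} at most $\lambda$ if
\[
\int_{B(c,R)}\ip{a,Uv^{\otimes j}}^2\,d\nu\le\lambda
\qquad\text{for every unit vector }a\in\ker G .
\]
If we knew the matrix
$\int_{B(c,R)}(Uv^{\otimes j})(Uv^{\otimes j})^\tran d\nu$, we could keep its
eigenvalues above $\lambda$. The loss would be at most $\lambda$. At most
$1/\lambda$ directions would remain, because the trace is at most $1$. The
discarded directions may account for most of that trace, but the next lemma shows
that they do little harm.

\begin{lemma}\label{lem:loss}
If the passes have losses at most $\lambda_1,\lambda_2,\dots$, then for all $j$ and
$S$,
\[
\norm{T_j(S)-P_jT_j(S)}^2\le\sum_l\sqrt{\lambda_l}.
\]
\end{lemma}
\begin{proof}
Consider a pass of loss at most $\lambda$ in stage $i\le j$. Let
$\Pi=U^\tran(I-G^\tran G)U$ be the projector onto the directions that it discards.
Extend $\Pi$ by the identity on the last $j-i$ factors. Over all passes in stages
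$1,\dots,j$, these extensions are mutually orthogonal and sum to $I-P_j$. So it
suffices to show that $\norm{(\Pi\otimes I)T_j(S)}^2\le\sqrt\lambda$.

Let $M_\Pi=\int_{B(c,R)}(\Pi v^{\otimes i})(\Pi v^{\otimes i})^\tran d\nu$. Then
$\norm{M_\Pi}\le\lambda$ and $\tr M_\Pi\le1$. Using $|\ip{v,v'}|\le1$ and
Cauchy--Schwarz,
\begin{align*}
\norm{(\Pi\otimes I)T_j(S)}^2
&=\iint_{S\times S}\ip{\Pi v^{\otimes i},\Pi v'^{\otimes i}}\ip{v,v'}^{j-i}\,d\nu\,d\nu\\
&\le\Big(\iint_{B(c,R)^2}\ip{\Pi v^{\otimes i},\Pi v'^{\otimes i}}^2d\nu\,d\nu\Big)^{1/2}
=\norm{M_\Pi}_F\le\sqrt\lambda .\qedhere
\end{align*}
\end{proof}

\section{Screening a PCA Step}\label{sec:screen}

We now implement a pass from noisy samples, without knowing which of them come from
near signals.

\subsection{Borell's Theorem}

For independent standard Gaussian vectors $z,z'$, let
$N_\rho f(z)=\E_{z'}f(\rho z+\sqrt{1-\rho^2}\,z')$ be the noise operator. For
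$a\ne0$ write $\norm f_a=(\E f^a)^{1/a}$.

\begin{theorem}[Reverse hypercontractivity \cite{Borell}]\label{thm:borell}
Let $f\ge0$ be measurable, and let $b<a<1$ be nonzero. If $0\le\rho$ and
$\rho^2\le(1-a)/(1-b)$, then $\norm{N_\rho f}_b\ge\norm f_a$.
\end{theorem}

We use only $a=1/2$, $b=-1$ and $\rho=1/2$. In that case the theorem reads
\begin{equation}\label{eq:borell}
\E\big[1/N_{1/2}f\big]\le\big(\E\sqrt f\big)^{-2}.
\end{equation}

\subsection{Applying Borell's Theorem}

Put $s^2=4t/R^2$ and $\kappa=1+4s^2=1+16t/R^2$.

\begin{lemma}\label{lem:pass}
Let $U$ be the current matrix in stage $j\le t$, with $D\ge1$ rows, and let
$\lambda,\beta\in(0,1)$. Using $\poly(d,t,D,\kappa^t,1/\lambda,1/\beta)$ samples,
operations and evaluations of $U$ on rank-one tensors, we can find a matrix $G$
such that, with probability at least $1-\beta$, the pass has loss at most
$14\lambda$ and $G$ has at most $\sqrt{2D}\,\kappa^t/\lambda$ rows.
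\end{lemma}

Set $\Lambda=\sqrt{2D}\,\kappa^t$. Let $J$ be the least positive integer for which
$K=(J\Lambda^2)^{1/4}$ is at least $D\kappa^t/\sqrt\lambda$. For a block
$y=(y_1,\dots,y_t)$ of vectors, define the features
\[
F(y)=U(y_1\otimes\dots\otimes y_j),\qquad
\bar F(y)=F(y)\,\mathbf 1[\norm{F(y)}\le K].
\]
Each sample is processed as follows.
\begin{enumerate}
\item Split it into $4t$ copies by Lemma~\ref{lem:split}. Subtract $c$ from each
copy and divide by $R$. Given $\mu$, this yields independent $N(v,s^2I_d)$ vectors.
Group them into four blocks $Y^1,\dots,Y^4$.
\item A \emph{blur} $\tilde Y$ of a block $Y$ is obtained by adding fresh
$N(0,3s^2I)$ noise. Draw $J$ blurs of $Y^3$ and $J$ blurs of $Y^4$, and compute the
weight
\[
W=\prod_{l=1}^J\Big(1-\ip{\bar F(\tilde Y^3_l),\bar F(\tilde Y^4_l)}^2/K^4\Big)\in[0,1].
\]
\item Draw one blur of $Y^1$ and one of $Y^2$. Output the symmetric part of
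$W\,\bar F(\tilde Y^1)\bar F(\tilde Y^2)^\tran$.
\end{enumerate}
Let $\hat M$ be the average output over $\lceil K^4/(\lambda^2\beta)\rceil$ fresh
samples. The rows of $G$ are the eigenvectors of $\hat M$ whose eigenvalues exceed
$2\lambda$.

Define $m(\mu)=\E[\bar F(\tilde Y^1)\mid\mu]$ and $\bar W(\mu)=\E[W\mid\mu]$. The
four blocks are independent given $\mu$, so
\[
M:=\E\hat M=\int\bar W(\mu)\,m(\mu)m(\mu)^\tran\,d\nu(\mu)\succeq0 .
\]

\begin{claim}\label{cl:screen}
(a) Every $\mu\in\R^d$ satisfies $\bar W(\mu)\norm{m(\mu)}^2\le\Lambda$.
(b) Every near $\mu$ satisfies $\bar W(\mu)\ge1/2$ and
$\norm{m(\mu)-Uv^{\otimes j}}\le\sqrt\lambda$.
\end{claim}
\begin{proof}
Fix $\mu$, and let
$V=\E[\ip{\bar F(\tilde Y^3),\bar F(\tilde Y^4)}^2\mid Y^3,Y^4]$. Then
$\bar W(\mu)=\E(1-V/K^4)^J$. Since $J=K^4/\Lambda^2$,
\begin{equation}\label{eq:sandwich}
1-V/\Lambda^2\le(1-V/K^4)^J\le e^{-V/\Lambda^2}\le\Lambda^2/V .
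\end{equation}

For (a), we may assume $m(\mu)\neq0$. Write $(Y^3,Y^4)=\mathbf v+sz$, where
$\mathbf v=(v,\dots,v)$ and $z$ is standard Gaussian in $\R^{2td}$. The blurred
pair equals $\mathbf v+2s(\tfrac12z+\tfrac{\sqrt3}2z')$. Hence $V=N_{1/2}f(z)$,
where $f(z)$ is the squared inner product of the clipped features of the two blocks
of $\mathbf v+2sz$. These blocks are independent, and each is distributed as a
blur, so $\E\sqrt f\ge\norm{m(\mu)}^2$. By \eqref{eq:borell} and
\eqref{eq:sandwich}, $\bar W(\mu)\le\Lambda^2/\norm{m(\mu)}^4$. Taking the
geometric mean with $\bar W(\mu)\le1$ proves (a).

For (b), the vectors in a blurred block are independent. Each has mean $v$ and
second moment matrix $vv^\tran+4s^2I\preceq\kappa I$. Therefore
$\E F=Uv^{\otimes j}$ and
$\E\bar F\bar F^\tran\preceq\E FF^\tran\preceq\kappa^tI_D$. It follows that
$\E V=\norm{\E\bar F\bar F^\tran}_F^2\le D\kappa^{2t}=\Lambda^2/2$, and
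\eqref{eq:sandwich} gives $\bar W(\mu)\ge1/2$. Clipping changes the mean by at most
$\E\norm F^2/K\le D\kappa^t/K\le\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pass}]
Each output has Frobenius norm at most $K^2$. By Chebyshev's inequality,
$\norm{\hat M-M}\le\lambda$ with probability at least $1-\beta$. Assume this holds.
By Weyl's inequality, the number of rows of $G$ is at most the number of
eigenvalues of $M$ above $\lambda$. By Claim~\ref{cl:screen}(a), that number is at
most $\tr M/\lambda\le\Lambda/\lambda$.

A unit vector $a\in\ker G$ has $a^\tran Ma\le3\lambda$. By
Claim~\ref{cl:screen}(b), we get $\int_{B(c,R)}\ip{a,m(\mu)}^2d\nu\le6\lambda$, and
then $\int_{B(c,R)}\ip{a,Uv^{\otimes j}}^2d\nu\le12\lambda+2\lambda$.
\end{proof}

\section{Iterative PCA Algorithm}\label{sec:iter}

The following theorem is the common core of our two algorithms. Its bound on the
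number of rows depends neither on $d$ nor on the prior.

\begin{theorem}\label{thm:pca}
Given $c,R,t$ and $\delta,\beta\in(0,1)$, let $\kappa=1+16t/R^2$. In time
$\poly(d,t,\kappa^t,1/\delta,1/\beta)$ we can compute a nested sequence in which
each $Q_j$ has at most $r=O(t^8\kappa^{4t}\delta^{-16})$ rows. With probability at
least $1-\beta$, it satisfies $\norm{T_j(S)-P_jT_j(S)}\le\delta$ for all $j\le t$
and all Borel sets $S\subseteq B(c,R)$.
\end{theorem}

\subsection{Algorithm Description}

Let $\theta=(\delta^2/50t)^2$ and $r=64(\kappa^t/\theta)^4$. For $j=1,\dots,t$, do
the following.
\begin{enumerate}
\item Set $U=Q_{j-1}\otimes I_d$.
\item While the number $D$ of rows of $U$ exceeds $r$, make the pass of
Lemma~\ref{lem:pass} on fresh samples. Use the threshold $\lambda=\theta D^{-1/4}$
and the failure probability $\beta/(t\log_2(2rd))$.
\item Set $Q_j=U$.
\end{enumerate}
If some pass does not at least halve $D$, we stop and return empty matrices.

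\subsection{Analysis}

A stage starts with $D\le rd$, so it makes at most $\log_2(2rd)$ passes. This gives
the running time. It also shows that all passes succeed with probability at least
$1-\beta$. A successful pass leaves at most $\sqrt2\,\kappa^tD^{3/4}/\theta$ rows,
which is at most $D/2$ because $D>r$. So in this event the algorithm does not stop
early.

Within a stage, the values of $D$ decrease geometrically and are at least $1$. The
sum of $D^{-1/8}$ over a stage is therefore at most $\sum_{l\ge0}2^{-l/8}<13$. By
Lemma~\ref{lem:loss}, the squared error is at most
$13t\sqrt{14\theta}\le50t\sqrt\theta=\delta^2$. This proves Theorem~\ref{thm:pca}.
\qed

\section{Locating the Heavy Points}\label{sec:locate}

\begin{theorem}\label{thm:locate}
There is an absolute constant $C$ and an algorithm with the following guarantee for
every prior $\nu$. It runs in time $\poly(d)\,e^{O(L)}$ and outputs a set $\cC$ of
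at most $\lceil e^{4L}\rceil$ points. With probability at least $1-e^{-L}$, every
$L$-heavy point is within distance $C\sqrt L$ of $\cC$.

When this holds and $\mu$ is $L$-heavy, the point of $\cC$ nearest to a new sample
$\mu+g$ is within $(C+8)\sqrt L$ of $\mu$, with probability at least $1-e^{-L}$.
\end{theorem}

The second statement follows from the first by Lemma~\ref{lem:nearest} with
$a=4\sqrt L$.

\subsection{Algorithm Description}

We fix a large integer constant $b$, and then a constant $A\ge24b$ that is large in
terms of $b$. Put
\[
t=bL,\qquad \varrho_h=2^hA\sqrt L,\qquad n_h=2^h\lceil e^{4L}\rceil .
\]
Let $h_0\ge1$ be the least integer with $\varrho_{h_0}\ge2\sqrt d$, and let
$\cC_{h_0}$ consist of $n_{h_0}$ samples. For $h=h_0,\dots,1$, we build a list
$\cL$ of candidates and then prune it.
\begin{enumerate}
\item Start with $\cL=\cC_h$.
\item For each $c\in\cC_h$ and each multiple $R$ of $\sqrt L$ in
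$[\varrho_h/4,2\varrho_h]$, run Theorem~\ref{thm:pca} with $\delta=e^{-2L}/2$ and
$\beta=1/n_h$.
\item For each resulting matrix $Q_t$, each row $T$ of it, and each $j\le t$,
repeat the following $\lceil e^{6t}\rceil n_h$ times. Contract all factors of $T$
except the $j$-th with independent standard Gaussian vectors, to obtain
$w\in\R^d$. If $w\ne0$, add the two points $c\pm Rw/\norm w$ to $\cL$.
\item Draw $n_{h-1}$ fresh samples. Let $\cC_{h-1}$ consist of their nearest points
in $\cL$.
\end{enumerate}
The output is $\cC=\cC_0$.

\subsection{Analysis: Rounding a Tensor}

An exponentially small correlation with $u^{\otimes t}$ is enough to recover $u$
approximately.

\begin{lemma}\label{lem:round}
Let $T\in(\R^d)^{\otimes t}$ and $u\in\R^d$ have norm $1$. Suppose that
$\ip{T,u^{\otimes t}}^2\ge\alpha$ and $t\ge\max\{5,\,3200\log_2(1/\alpha)\}$. Then
for some $j$, the random contraction $w$ of Step~3 is nonzero and makes an angle of
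at most $1/20$ with $u$ or $-u$, with probability at least $e^{-6t}$.
\end{lemma}
\begin{proof}
Decompose $T=\sum_{\sigma\subseteq[t]}T_\sigma$ orthogonally, where $T_\sigma$ has
its factors in $\sigma$ projected onto $u^\perp$ and the others onto $u$. Let
$Z=\sum_\sigma2^{-|\sigma|}\norm{T_\sigma}^2\ge\alpha$, and define the distribution
$\pi(\sigma)=2^{-|\sigma|}\norm{T_\sigma}^2/Z$. Since $\E_\pi2^{|\sigma|}=1/Z$,
Jensen's inequality gives $\E_\pi|\sigma|\le\log_2(1/\alpha)$. Fix an index $j$ for
which $\pi_j:=\Pr_\pi[j\in\sigma]\le1/3200$.

Let $\xi=\ip{w,u}^2$ and $\zeta=\norm w^2-\xi$. First draw the $t-1$ vectors from
$N(u,I_d)$ instead of $N(0,I_d)$, and denote this law by $\Pr'$. Their second
moment matrix is $I+uu^\tran$, so
\[
\E'\xi=2^{t-1}Z(1-\pi_j),\qquad \E'\zeta=2^tZ\pi_j\le\E'\xi/800 .
\]
For the event $\mathcal E=\{\xi>400\zeta\}$, we obtain
\[
\tfrac12\E'\xi\le\E'[\xi-400\zeta]\le\E'[\xi\mathbf 1_{\mathcal E}]
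\le(\E'\xi^2\cdot{\Pr}'[\mathcal E])^{1/2}.
\]
The variable $\xi$ is the square of a polynomial of degree less than $t$ in
Gaussian variables. Hence $\E'\xi^2\le9^t(\E'\xi)^2$ by hypercontractivity
\cite{OD}, and $\Pr'[\mathcal E]\ge9^{-t}/4$.

The density of $\Pr'$ with respect to $\Pr$ has second moment $e^{t-1}$. By
Cauchy--Schwarz, $\Pr[\mathcal E]\ge e^{-t}\,81^{-t}/16\ge e^{-6t}$. On
$\mathcal E$, the tangent of the angle is less than $1/20$.
\end{proof}

\subsection{Analysis: Correctness}

Choose a maximal set of heavy points at pairwise distances greater than $2\sqrt L$,
and call them \emph{targets}. Their balls of radius $\sqrt L$ are disjoint, so
there are at most $e^L$ targets. Every heavy point is within $2\sqrt L$ of a
target. We show that, with high probability, every target is within $\varrho_h$ of
$\cC_h$ for each $h$. The theorem then holds with $C=A+2$.

All calls in Step~2 have $R\ge A\sqrt L/4$, and hence
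$\kappa^t\le e^{16t^2/R^2}\le e^L$. So the number of rows is $r=O(t^8e^{36L})$,
with an absolute constant.

\begin{claim}\label{cl:cand}
If a target $z$ is within $\varrho_h$ of $\cC_h$, then it is within $\varrho_h/4$
of $\cL$, with probability at least $1-2/n_h$.
\end{claim}
\begin{proof}
Let $c\in\cC_h$ be nearest to $z$. We may assume $\norm{z-c}>\varrho_h/4$. One of
the radii in Step~2 satisfies $\sqrt L\le R-\norm{z-c}\le2\sqrt L$. Assume that the
call for this $c$ and $R$ succeeds.

Let $u=(z-c)/\norm{z-c}$ and $S=B(z,\sqrt L)\subseteq B(c,R)$. Every $\mu\in S$ has
$\ip{v,u}\ge1-3\sqrt L/R\ge1-1/(2b)$. Therefore
\[
\ip{T_t(S),u^{\otimes t}}\ge e^{-L}(1-1/(2b))^{bL}\ge e^{-2L}.
\]
Since $\norm{T_t(S)}\le1$, we get
$\norm{Q_tu^{\otimes t}}\ge e^{-2L}-\delta=e^{-2L}/2$. So some row $T$ has
$\ip{T,u^{\otimes t}}^2\ge\alpha:=e^{-4L}/(4r)$. Here
$\log_2(1/\alpha)=O(L+\log t)$ with an absolute constant. For $b$ large enough,
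Lemma~\ref{lem:round} therefore applies.

Except with probability $e^{-n_h}\le1/n_h$, some repetition in Step~3 succeeds. It
adds a point within $R/20+2\sqrt L\le\varrho_h/4$ of $z$.
\end{proof}

We turn to Step~4. Except with probability $e^L/n_{h-1}$, some sample has its
signal $\mu$ in $B(z,\sqrt L)$. Take the first such sample. Its noise is
independent of $\mu$ and $\cL$. By Lemma~\ref{lem:nearest} with $a=\varrho_h/16$,
the selected candidate is within
\[
\varrho_h/4+2\sqrt L+\varrho_h/8\le\varrho_{h-1}
\]
of $z$, except with probability $|\cL|\exp(-4^hA^2L/512)$. We have
$|\cL|\le A\,8^he^{O(L)}$, where the constant in the exponent depends only on $b$.
For $A$ large enough, this failure probability is at most $1/n_h$. In total, round
$h$ loses a given target with probability at most $(3+2e^L)/n_h\le3e^L/n_h$.

For the initial list, some sample has its signal in $B(z,\sqrt L)$ except with
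probability $e^L/n_{h_0}$. The noise of the first such sample has length at most
$\sqrt d+\varrho_{h_0}/4$, except with probability
$e^{-\varrho_{h_0}^2/32}\le1/n_{h_0}$. That sample is then within $\varrho_{h_0}$
of $z$. Summing over all targets and rounds, the total failure probability is at
most $4e^{-2L}\le e^{-L}$.

\subsection{Analysis: Performance}

We have $2^{h_0}=O(\sqrt d)$, so all lists have size $\poly(d)\,e^{O(L)}$. Each
call to Theorem~\ref{thm:pca} takes time $\poly(d)\,e^{O(L)}$. A contraction needs
$d$ evaluations of $Q_t$ on rank-one tensors. This completes the proof of
Theorem~\ref{thm:locate}. \qed

\section{Density Estimation}\label{sec:density}

\begin{theorem}\label{thm:density}
There is an algorithm with the following guarantee for every prior $\nu$. It runs
in time $\poly(d)\,e^{O(L)}$ and outputs a density $\hat p$. With probability at
least $1-4e^{-L}$,
\[
d_H^2(\hat p,p)\le16\,\eta_L+144\,e^{-L}.
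\]
The density $\hat p$ can be evaluated up to its normalizing constant in time
$\poly(d)\,e^{O(L)}$, and sampled within the same expected time.
\end{theorem}

\subsection{Algorithm Description}

Put $\tau=e^{-L}$. Run Theorem~\ref{thm:locate} to get $\cC$, and let $n=|\cC|$. In
this section $R=\lceil(C+1)\sqrt L\rceil$ and $t=16R^2$. Define the reference
density and the weights
\[
q(x)=\frac1n\sum_{c\in\cC}\gamma(x-c),\qquad \omega_c(x)=\frac{\gamma(x-c)}{q(x)} .
\]

\paragraph{Features.}
For each $c\in\cC$, run Theorem~\ref{thm:pca} with $\delta=e^{-t}$ and
$\beta=\tau/n$. Here $\kappa=257$, so the resulting matrices $Q_{c,j}$ have at most
$r=e^{O(L)}$ rows. For $Z=(Z_1,\dots,Z_t)$ as in Lemma~\ref{lem:split}, put
$x_a=x+Z_a-\bar Z$ and
\[
h_c(x;Z)=\Big(\frac{R^j}{j!}\,Q_{c,j}(x_1\otimes\dots\otimes x_j)\Big)_{j=0}^t .
\]
Draw and store $\lceil e^{2t}\rceil$ independent copies of $Z$, and let $h_c(x)$ be
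the average of $h_c(x;Z)$ over them. Set $K=\sqrt r\,e^{2t}$ and
$\bar h_c=h_c\mathbf 1[\norm{h_c}\le K]$. The feature map is
\[
\phi(x)=\frac1{nK}\big(\omega_c(x)\,\bar h_c(x-c)\big)_{c\in\cC}.
\]
It satisfies $\norm{\phi(x)}\le1$, because $\sum_c\omega_c=n$. Let
$B=nK\sqrt{n(t+1)}$ and $\delta_0=\tau/B^2$.

\paragraph{Fitting.}
For a matrix $\Sigma\succeq0$, define
\[
u(x)=\sqrt{\tau^2+\phi(x)^\tran\Sigma\,\phi(x)},\qquad
\Gamma=\E_p\big[\phi\phi^\tran/u^2\big]-\E_q\big[\phi\phi^\tran/u\big].
\]
Start with $\Sigma=0$. In each iteration, use fresh samples from $p$ and $q$ to
estimate $\E_qu$ to within $\tau$, and $\Gamma$ to within $\delta_0$ in spectral
norm. Then apply the first of the following rules that is applicable.
\begin{enumerate}
\item If the estimate of $\E_qu$ exceeds $1+4\tau$, replace $\Sigma$ by
$(1-\tau)\Sigma$.
\item If the top eigenvalue of the estimate of $\Gamma$ exceeds $2\delta_0$, add
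$\delta_0\tau^4aa^\tran$ to $\Sigma$, where $a$ is a top unit eigenvector.
\item Stop, and output $\hat p=uq/\E_qu$.
\end{enumerate}

\subsection{Analysis: The Features}

Assume that Theorem~\ref{thm:locate} and all calls to Theorem~\ref{thm:pca}
succeed. Let $S_c$ be the set of $\mu\in B(c,R)$ whose nearest center is $c$, with
ties broken in a fixed order. Define
\[
p_0(x)=\sum_c\int_{S_c}\gamma(x-\mu)\,d\nu(\mu),\qquad \psi=p_0/q,\qquad
\eta=1-\int p_0 .
\]
Then $0\le p_0\le p$. The sets $S_c$ contain all heavy points, so $\eta\le\eta_L$.

\begin{lemma}\label{lem:features}
With probability at least $1-\tau$, some vector $a^*$ with $\norm{a^*}\le B$
satisfies $\norm{\ip{a^*,\phi}-\psi}_{L^2(q)}\le\tau$.
\end{lemma}
\begin{proof}
Fix $c$. Write $w=\mu-c$ and $T_j=T_j(S_c)$, and let
$f_c(x)=\int_{S_c}e^{\ip{w,x}-\norm w^2/2}d\nu$. Then
$\psi(x)=\sum_c\omega_c(x)f_c(x-c)$. We first approximate $f_c$ in $L^2(\gamma)$.

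For tensors $E=(E_0,\dots,E_t)$ of orders $0,\dots,t$, put
$\Phi_E(x,Z)=\sum_j\frac{R^j}{j!}\ip{E_j,x_1\otimes\dots\otimes x_j}$. When
$x\sim\gamma$, the vectors $x_a$ are independent with law $N(0,tI_d)$. Hence
\begin{equation}\label{eq:Phi}
(\E_{x,Z}\Phi_E^2)^{1/2}\le\sum_j\frac{(R\sqrt t)^j}{j!}\norm{E_j}
\le e^{t/4}\max_j\norm{E_j}.
\end{equation}

Next, let $\He_j$ be the monic Hermite polynomial. For $w\neq0$ we have
\[
\E_Z\prod_{a\le j}\ip{w,x_a}=\norm w^j\He_j(\ip{w,x}/\norm w).
\]
Indeed, both sides are polynomials in $x$ with mean $\ip{w,y}^j$ under
$x\sim N(y,I_d)$, for every $y$, and Gaussian convolution is injective on
polynomials. By the generating function of the Hermite polynomials, $\E_Z\Phi_T$ is
the Hermite expansion of $f_c$ truncated at degree $t$. The remaining terms have
$L^2(\gamma)$ norm at most
\[
\Big(\sum_{j>t}R^{2j}/j!\Big)^{1/2}\le\Big(\sum_{j>t}(e/16)^j\Big)^{1/2}\le2^{-t}.
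\]

Take $a_c=(Q_{c,j}T_j)_{j=0}^t$, which has norm at most $\sqrt{t+1}$. Then
$\ip{a_c,h_c(x;Z)}=\Phi_E(x,Z)$ with $E_j=P_jT_j$. By \eqref{eq:Phi}, replacing
$T_j$ by $P_jT_j$ costs at most $e^{t/4}\delta\le2^{-t}$. Replacing $\E_Z$ by the
stored average costs at most $e^{t/4}e^{-t}\le2^{-t}$ in expectation.

Clipping adds at most $\norm{f_c\mathbf 1[\norm{h_c}>K]}_{L^2(\gamma)}$. We have
$\norm{f_c}_{L^4(\gamma)}\le e^{3R^2/2}$ and $\E\norm{h_c}^2\le re^{t/2}$. By the
inequalities of H\"older, Markov and Jensen, the expected cost of clipping is at
most $e^{3R^2/2}(re^{t/2}/K^2)^{1/4}\le2^{-t}$. Altogether,
$\E\norm{\ip{a_c,\bar h_c}-f_c}_{L^2(\gamma)}\le4\cdot2^{-t}$.

Finally, let $a^*=nK(a_c)_{c\in\cC}$. Since $\omega_c\le n$, every function $e$
satisfies
$\norm{\omega_c\,e(\cdot-c)}_{L^2(q)}\le\sqrt n\,\norm e_{L^2(\gamma)}$. The
expected total error is thus at most $4n^{3/2}2^{-t}$. This is at most $\tau^2$,
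because $n\le2e^{4L}$ and $t\ge16L$. Markov's inequality completes the proof.
\end{proof}

\subsection{Analysis: Number of Iterations}

\begin{lemma}\label{lem:stop}
If all estimates are accurate, the fitting stops after $\poly(B/\tau)$ iterations.
At that point $\E_qu\le1+5\tau$ and $\Gamma\preceq3\delta_0I$.
\end{lemma}
\begin{proof}
The two inequalities follow from the stopping rule. To bound the number of
iterations, consider the potential $\Psi=\E_p\log u-\E_qu$. Let $u'$ denote the
function after an update.

Under Rule~1 we have $\E_qu\ge1+3\tau$ and $u'^2=u^2-\tau(u^2-\tau^2)$. Hence
$\log u'\ge\log u-\tau/2-\tau^2/2$. By concavity of the square root and $u\ge\tau$,
also $u'\le u-\tau(u-\tau)/2$. So $\Psi$ increases by at least $\tau^2/2$.

Under Rule~2 we have $a^\tran\Gamma a\ge\delta_0$ and $u'^2=u^2+\sigma y^2$, where
$\sigma=\delta_0\tau^4$ and $y=\ip{a,\phi}\in[-1,1]$. Hence
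\[
\log u'\ge\log u+\frac{\sigma y^2}{2u^2}-\frac{\sigma^2}{4\tau^4},\qquad
u'\le u+\frac{\sigma y^2}{2u}.
\]
So $\Psi$ increases by at least $\delta_0^2\tau^4/4$.

Initially $\Psi=\log\tau-\tau$. After $N$ updates we have $u^2\le1+N$ everywhere,
and so $\Psi\le\frac12\log(1+N)$. Since $\Psi$ grows linearly in $N$, the bound
follows.
\end{proof}

\subsection{Analysis: Correctness}

Let $y=\ip{a^*,\phi}$ be given by Lemma~\ref{lem:features}. Below, $\E$ denotes
expectation under $q$. Since $p_0\le p$ and $\Gamma\preceq3\delta_0I$,
\[
\E[\psi y^2/u^2]\le\E_p[y^2/u^2]\le\E[y^2/u]+3\tau .
\]
The outliers have dropped out, because the test function $y^2/u^2$ is nonnegative.
Using $2|y|/u\le1+y^2/u^2$, we obtain
\begin{equation}\label{eq:one}
2\,\E[\psi|y|/u]\le\E\psi+\E[y^2/u]+3\tau .
\end{equation}
On the other hand, $y^2=2\psi|y|-\psi^2+(|y|-\psi)^2$, and
$\E[(|y|-\psi)^2/u]\le\E(y-\psi)^2/\tau\le\tau$. Therefore
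\begin{equation}\label{eq:two}
\E[y^2/u]\le2\,\E[\psi|y|/u]-\E[\psi^2/u]+\tau .
\end{equation}
Adding \eqref{eq:one} and \eqref{eq:two} gives $\E[\psi^2/u]\le\E\psi+4\tau$. Since
$\E\psi=1-\eta$ and $\E u\le1+5\tau$,
\[
\int(\sqrt{p_0}-\sqrt{uq})^2\le\E\frac{(\psi-u)^2}{u}
=\E[\psi^2/u]-2\E\psi+\E u\le\eta+9\tau .
\]
Also $\int(\sqrt p-\sqrt{p_0})^2\le\int(p-p_0)=\eta$. So $\sqrt{uq}$ is within
$2\sqrt{\eta+9\tau}$ of the unit vector $\sqrt p$ in $L^2$. Normalizing at most
doubles this distance, and thus $d_H^2(\hat p,p)\le16\eta_L+144\tau$.

\subsection{Analysis: Performance}

We cap the number of iterations at the bound of Lemma~\ref{lem:stop}, which is
$e^{O(L)}$. Then $\tau\le u\le e^{O(L)}$ throughout, and all estimated quantities
are bounded by $e^{O(L)}$. By Chebyshev's inequality, $e^{O(L)}$ samples make all
estimates accurate with probability at least $1-\tau$. The centers, the calls to
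Theorem~\ref{thm:pca} and the features each fail with probability at most $\tau$.
Evaluating $u$ takes time $\poly(d)\,e^{O(L)}$. Rejection sampling from $q$ yields
a sample of $\hat p$ after $e^{O(L)}$ trials in expectation. This completes the
proof of Theorem~\ref{thm:density}. \qed

\medskip
Since $d_H^2\le2$ always, the theorem also bounds the expected error. Combining it
with Lemma~\ref{lem:eta} gives the results stated in the introduction.

\begin{corollary}\label{cor:main}
Let $0<\eps<1$.
\begin{enumerate}
\item[(a)] If $k$ balls of radius $R_0$ contain all but $\eta$ of $\nu$, we can
achieve $\E\,d_H^2(\hat p,p)\le16\eta+\eps$ in time
$\poly(d,k,1/\eps)\,e^{O(R_0^2)}$.
\item[(b)] If $I(\mu;X)\le I$, we can achieve $\E\,d_H^2(\hat p,p)\le\eps$ in time
$\poly(d/\eps)\,e^{O(I/\eps)}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $L=\Theta(1+R_0^2+\log(k/\eps))$ in (a), and
$L=\Theta(1+I/\eps+\log(1/\eps))$ in (b).
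\end{proof}

Proposition~\ref{prop:lower} shows that the exponent in (b) cannot be improved.

\appendix
\section{Additional Material on Mutual Information}\label{app:info}

\paragraph{The Haussler--Opper inequality.}
Assume $I(\mu;X)<\infty$, and let $f(x)=\int\gamma(x-\mu')^{1/2}d\nu(\mu')$. Under
the joint law of $(\mu,X)$, the variable $p(X)\gamma(X-\mu)^{-1/2}/f(X)$ has mean
$1$. Its logarithm therefore has mean at most $0$, and
\[
I(\mu;X)=\E\log\frac{\gamma(X-\mu)}{p(X)}\ge-\E\log\frac{f(X)}{\gamma(X-\mu)^{1/2}}
\ge-\E_\mu\log\int f(x)\gamma(x-\mu)^{1/2}dx .
\]
The last step is Jensen's inequality for fixed $\mu$. The right-hand side equals
$\E\,\ell(\mu)$, because
$\int\gamma(x-\mu)^{1/2}\gamma(x-\mu')^{1/2}dx=e^{-\norm{\mu-\mu'}^2/8}$.

\paragraph{A matching lower bound.}
The following is a routine application of Assouad's method.

\begin{proposition}\label{prop:lower}
Let $I\ge2$ and $0<\eps\le1/9$. An estimator that achieves
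$\E\,d_H^2(\hat p,p)\le\eps$ for all priors on $\R$ with $I(\mu;X)\le I$ needs more
than $\frac12\lfloor e^{I/(18\eps)}\rfloor$ samples.
\end{proposition}
\begin{proof}
Let $k=\lfloor e^{I/(18\eps)}\rfloor$, and draw $b\in\{0,1\}^k$ uniformly. The
prior puts mass $1-9\eps$ at $0$ and mass $9\eps/k$ at each point
$\Delta(2i+b_i)$, for $i=1,\dots,k$. Its entropy is at most
$\log2+9\eps\log k\le I$, and this bounds the mutual information.

The intervals $J_i=[\Delta(2i-\frac12),\Delta(2i+\frac32))$ are disjoint. Let $p$
and $p'$ be densities whose bit vectors differ only in $b_i$. As
$\Delta\to\infty$, the integral $\int_{J_i}(\sqrt p-\sqrt{p'})^2$ tends to
$18\eps/k$. Fix $\Delta$ so large that all these integrals are at least $9\eps/k$.

With at most $k/2$ samples, the $i$-th atom is never drawn with probability at
least $1/2$. In that case $b_i$ remains uniform given the data and the other bits,
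and the expected loss on $J_i$ is at least $9\eps/(4k)$. Summing over $i$ gives an
expected loss of at least $9\eps/8>\eps$.
\end{proof}

\end{document}
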